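\documentclass[reqno]{amsart}
\usepackage{amssymb}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{remark}{Remark}
\newtheorem{definition}{Definition}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\D}{{\mathcal D}}
\newcommand{\G}{{\mathcal G}}
\newcommand{\J}{{\mathcal J}}
\newcommand{\U}{{\mathcal U}}
\newcommand{\LL}{{\mathcal L}}
\newcommand{\BB}{{\mathcal B}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\m}{{\mathfrak m}}
\newcommand{\q}{{\mathfrak q}}
\newcommand{\tO}{\tilde O}

\begin{document}

\title[Nonlinear Anderson model]{Growth of moments in the nonlinear Anderson model on $\Z^d$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the cubic Schr\"odinger equation on $\Z^d$, $d\ge 1$, with a random potential, at strong disorder and weak nonlinearity. For the linear equation the second moment of a solution never exceeds a fixed multiple of its initial value. We prove that for the nonlinear equation this bound almost surely fails, as does any polynomial bound: arbitrarily distant sites $x$ receive a mass of almost $1/|x|$ from wave packets initially localized within distance $O(\log|x|)$ of the origin. The transfer is due to Arnold diffusion between three weakly coupled breathers and an eigenstate at the edge of the spectrum.

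\bigskip

{\it MSC 2020:} 35Q55, 37K60, 37J40, 82B44.
\end{abstract}

\maketitle

\section{Introduction}

A strong random potential suppresses the transport of linear waves in any dimension \cite{An,AM}. This effect has been observed with ultracold atoms \cite{Bi} and with light in photonic lattices \cite{Sc}. In both cases the waves interact, and a basic question is how much of the localization survives the interaction. The standard model is the \emph{nonlinear Anderson model}
\begin{equation}\label{NLS}
i\dot u=Hu\pm|u|^2u,\qquad H=-\epsilon\Delta+V,\qquad u(t)\in\ell^2(\Z^d),
\end{equation}
where $\Delta u(x)=\sum_{|y-x|=1}(u(y)-u(x))$ and the $V(x)$ are independent random variables. Strong disorder means $0<\epsilon\ll1$, and the conserved mass $\|u\|^2$ is the strength of the nonlinearity. Spreading is measured by the moments $M_p(u)=\sum_x(1+|x|)^p|u(x)|^2$. The linear equation is \emph{dynamically localized} \cite{Ai,AW}: almost surely
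\begin{equation}\label{DL}
\sup_t M_p(u(t))\le C(V,p)\,M_p(u(0))\qquad\mbox{for all solutions.}
\end{equation}

Whether the nonlinearity destroys dynamical localization has been debated for a long time; see the review \cite{FKS}. Simulations show a subdiffusive growth of $M_2$ \cite{PS,Fl}, and Basko \cite{Ba} argued that the transport is due to Arnold diffusion driven by chaotic triples of sites. The rigorous results in the literature go in the opposite direction. Special solutions which stay localized forever were constructed in \cite{BW}, following \cite{FSW}. Localization of the mass for long times was proved in \cite{WZ,CSZ} for $d=1$ and in \cite{CSW} for any $d$. For $d=1$, Mi, Sun, Wang and Zhao \cite{MSWZ} recently obtained the bound (\ref{DL}), with $p=2$, for data with small second moment and for times superpolynomial in the small parameters. Arnold diffusion in infinite lattices has been established for pendulums with specially designed couplings \cite{KLS,GG}; in (\ref{NLS}) there is no such freedom.

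Here we prove that (\ref{DL}) is almost surely false for (\ref{NLS}). This holds in every dimension, for both signs, and under an arbitrarily small bound on the mass, provided that $\epsilon$ is small enough. For infinitely many sites $x$ we find a finitely supported datum and a time $t\le e^{C|x|}$ such that
\[
|u(0,y)|\le|x|^Ce^{-c|y|}\quad\mbox{for all }y,\qquad |u(t,x)|^2\ge|x|^{-1-15\beta},
\]
where $\beta>0$ is as small as we like (Theorem \ref{main}). The second moment thus grows from $O(\log^2|x|)$ to $|x|^{1-15\beta}$. As in the theorem of \cite{CKSTT} on Sobolev norms, the growth is finite but arbitrarily large, and the datum depends on $x$. We do not prove that a single solution has unbounded moments.

The datum consists of three one-site breathers at mutual distance of order $\log|x|$. Their amplitudes compensate the potential, so that all three oscillate at the frequency of the ground state of a large box; this state is localized at $x$. Two of the breathers form a slow pendulum, which the third one makes chaotic. Each turn of the pendulum shifts its phase by about $\pi$, and by choosing the times of the turns we rectify the tunneling current towards $x$. This current is exponentially small, so all the other modes must be controlled for an exponentially long time. Working at the edge of the spectrum makes this possible without any non-resonance condition, because there the energy of the other modes has a sign and the Green functions are positive.

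In \S\ref{S2} we state the assumptions, and in \S\ref{S3} we construct the four modes. In \S\ref{S4} we find an almost invariant manifold, in \S\ref{S5} we derive the equations of motion on it, and in \S\ref{S6} we prove its stability. In \S\ref{S7} we study the pendulum, and in \S\ref{S8} we prove the main result. The probabilistic estimates are in the appendix.

\subsection*{Notation}
By $|x-y|$ we denote the graph distance, and by $\|\cdot\|$ the $\ell^2$ or operator norm. We set $u\cdot v=\sum u(x)v(x)$ and $\langle u,v\rangle=\mathrm{Re}\,\bar u\cdot v$.

The large parameter is an integer $L$; $o(1)$ refers to $L\to\infty$, and $C,c>0$ are constants independent of $L$. Given a small $\eta>0$, we write $f\prec h$, or $f=\tO(h)$, if $\|f\|\le L^{C\eta}h$ for large $L$, with $C$ depending only on $d$. We write $f\asymp h$ if $f\prec h\prec f$. A quantity is $O(L^{-\infty})$ if it is smaller than any power of $L$, and it is \emph{negligible} if it is $O(e^{-cL\log L})$.

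\section{The model and the assumptions}\label{S2}

{\bf Hyp.1} {\it The $V(x)$ are independent and identically distributed on $[0,1]$, with a density which lies between two positive constants.}

{\bf Hyp.2} {\it Two numbers $\m\in(0,1)$ and $\beta\in(0,\frac1{20})$ are fixed, and $\epsilon>0$ is small enough, depending on $d$, $\m$, $\beta$ and the density.}

\smallskip

We first choose $\eta$ small with respect to $\beta$, so that the finitely many factors $L^{C\eta}$ met below are absorbed by the powers of $L^\beta$ which accompany them. Then we fix $\epsilon$, and finally we take $L$ large. Whenever we use the smallness of a quantity $C\epsilon^c$, the constant $C$ is independent of $\epsilon$.

Equation (\ref{NLS}) is an ordinary differential equation in $\ell^2$ which conserves mass and energy. Its solutions are global and depend smoothly on the data.

\begin{remark}
The substitution $u\to(-1)^{|x|}e^{-i(1+4d\epsilon)t}\bar u$ changes the sign of the nonlinearity and replaces $V$ by $1-V$. Hence we only treat the sign $-$.
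\end{remark}

Let $\Lambda=[-L,L]^d\cap\Z^d$, and let $\T$ be $\Lambda$ with periodic boundary conditions. If $A$ is a subset of $\Z^d$ or of $\T$, then $H_A$ is the restriction to $A$ of the corresponding matrix $H$. We use two standard estimates at strong disorder (\cite{AM,Ai} and \cite[Chapters 6, 7, 10]{AW}). With $C$ depending only on $d$ and on the density,
\begin{align}
\E\,|(H_A-E)^{-1}(x,y)|^{1/2}&\le C(C\epsilon)^{|x-y|/2}\qquad(A\mbox{ finite},\ E\in\R),\label{FM}\\
\E\sup_{|F|\le1}|F(H_A)(x,y)|&\le C(C\epsilon)^{|x-y|/4},\label{EC}
\end{align}
where the supremum is over Borel functions.

\begin{remark}
By (\ref{EC}), almost surely $\|1_{|x|\ge2R}e^{-itH}u\|\le\|1_{|x|\ge R}u\|+C(V)e^{-cR}\|u\|$ for all $t$, $R$, $u$. Squaring and summing with weights $R^{p-1}$ gives (\ref{DL}).
\end{remark}

\section{Preliminary results. Edge state and breathers}\label{S3}

\subsection{Choice of the sites}
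Let $E>0$ be the lowest eigenvalue of $H_\T$ and let $\psi>0$ be its normalized eigenvector. Set
\[
\gamma=L^{-\eta},\qquad B=\{|x|\le\log^2L\},\qquad G_A=(H_A-E)^{-1}.
\]
If $H_A>E$, then $G_A=\frac12\sum_{l\ge0}(1-\frac12(H_A-E))^l$ is a series of matrices with non-negative entries. Thus $G_A(x,y)$ is non-negative and increases with $A$ and with $E$. Moreover
\begin{equation}\label{path}
G_A(x,y)\ge\tfrac12(\epsilon/2)^l\quad\mbox{if a path of length $l$ joins $x$ to $y$ in $A$.}
\end{equation}
The following lemma is proved in the appendix.

\begin{lemma}\label{good}
There is $c_0>0$ such that, for all large $L$, the following hold with probability at least $c_0$.
\begin{itemize}
\item[i.] If $A$ is $\Z^d$, $\T$, or $\T$ minus one site, then $|F(H_A)(x,y)|\le L^{3d}\epsilon^{|x-y|/8}$ for $|F|\le1$, $x\in\Lambda$ and all $y$.
\item[ii.] $E\le\epsilon$, and there is a site $x_4$ with $L/2000\le|x_4|\le L/1000$ and $H_{\T\setminus\{x_4\}}\ge E+\gamma$.
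\item[iii.] $H_B>E$. There are sites $x_1,x_2,x_3$ on the first axis, with $|x_j|\le C\log L$ and $x_1$ between the other two, such that
\[
\epsilon^{|x_1-x_2|}\asymp L^{-2-20\beta},\qquad\epsilon^{|x_1-x_3|}\asymp L^{-2-21\beta},\qquad\psi(x_3)\le\psi(x_1).
\]
For $j=1,2,3$ we have $\m/8\le V(x_j)\le\m/4$ and
\begin{equation}\label{GB}
G_B(x,y)\le\epsilon^{|x-y|-\eta(1+|x-x_j|+|y-x_j|)},\qquad x,y\in B.
\end{equation}
\end{itemize}
\end{lemma}

From now on $V$ satisfies i--iii. All estimates are uniform in such $V$, and on $\ell^2(\T)$ we write $H$ for $H_\T$.

By ii and interlacing, $H-E\ge\gamma$ on $\psi^\perp$. Let $b_j$ be $\epsilon$ times the indicator of the neighbors of $x_j$. Since $\psi=\psi(x_4)(\delta_{x_4}+G_{\T\setminus\{x_4\}}b_4)$, we have $\psi(x_4)\asymp1$. Let $\psi_1\perp\psi$ solve
\[
(H-E)\psi_1=\psi^3-(\psi\cdot\psi^3)\psi .
\]
Then $\psi_1\prec1$, and by i
\begin{equation}\label{psi}
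\psi(x)+|\psi_1(x)|\le L^C\epsilon^{|x-x_4|/8}.
\end{equation}

\begin{lemma}\label{form}
Let $\q(\rho)=\langle(H-E)\rho,\rho\rangle$. There is a function $\varkappa$ on $\T$ such that $|\rho(x)|^2\le\varkappa(x)\q(\rho)$ whenever $\psi\cdot\rho=0$ or $\rho(x_4)=0$, and
\[
\sum_{x\ne x_j}\epsilon^{|x-x_j|/2}\varkappa(x)\le\epsilon^{1/4},\qquad j=1,2,3.
\]
\end{lemma}

\begin{proof}
We have $\q(\rho)\ge\gamma\|\rho\|^2$, and we take $\varkappa(x)=1/\gamma$ if $|x|>\frac12\log^2L$. For the other $x$ let $\varphi=G_B(\cdot,x)$, extended by zero. Then $\q(\varphi)=G_B(x,x)$, and $(H-E)\varphi=\delta_x+O(L^{-\infty})$ by (\ref{GB}). The Cauchy--Schwarz inequality for the non-negative form $\q$ allows us to take $\varkappa(x)=2G_B(x,x)$. The sum is then estimated by (\ref{GB}).
\end{proof}

\subsection{Breathers in the anticontinuous limit}
At $\epsilon=0$, sites with different potentials can be given a common frequency by adjusting their amplitudes, and these states can be continued by the Implicit Function Theorem. This is the method of MacKay and Aubry \cite{MA}; see \cite{KA} for random lattices and \cite{Sa} for tilted ones.

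\begin{lemma}\label{breather}
For $j=1,2,3$ there are real functions $Q_j$, $R_j$ supported in $B$ such that
\[
(H_B-E)Q_j=Q_j^3,\qquad(H_B-E-3Q_j^2)R_j=-Q_j,
\]
and $|Q_j(x)|+|R_j(x)|\le C\epsilon^{(1-9\eta)|x-x_j|}$. Up to errors $O(\epsilon^\eta)$,
\[
Q_j(x_j)=V(x_j)^{1/2},\qquad R_j(x_j)=\tfrac12V(x_j)^{-1/2},\qquad m_j:=2Q_j\cdot R_j=1 .
\]
\end{lemma}

\begin{proof}
Let $\|u\|_s=\max|u(x)|\epsilon^{-s|x-x_j|}$, with $1-9\eta\le s\le1-3\eta$. Put $l=|x-x_j|$ and $l'=|y-x_j|$. If $l+l'\ge1$, then (\ref{GB}) and $|x-y|\ge|l-l'|$ give
\[
G_B(x,y)\epsilon^{3sl'-sl}\le\epsilon^{\eta(l+l')},\qquad G_B(x,y)\epsilon^{(1-3\eta)l'-(1-9\eta)l}\le\epsilon^{\eta(l+l')}.
\]
The equation for $G_B$ at $x_j$ gives $G_B(x_j,x_j)=V(x_j)^{-1}+O(\epsilon)$. By the first inequality, on bounded sets for $\|\cdot\|_s$ the map $Q\mapsto G_BQ^3$ is $O(\epsilon^\eta)$-close in $C^1$ to $Q\mapsto V(x_j)^{-1}Q(x_j)^3\delta_{x_j}$. The latter has the nondegenerate fixed point $V(x_j)^{1/2}\delta_{x_j}$. With $s=1-3\eta$ we obtain $Q_j$. With $s=1-9\eta$, using also the second inequality, we solve $R=3G_B(Q_j^2R)-G_BQ_j$.
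\end{proof}

\subsection{Tunneling coefficients}
Let $S=\{x_1,x_2,x_3,x_4\}$ and $U_0=\sum_{j\le3}Q_j^2$. Define
\[
{\mathcal A}=H_{\T\setminus S}-E-U_0,\qquad\G={\mathcal A}^{-1},\qquad h_j=\delta_{x_j}+\G b_j,\qquad J_{jk}=b_j\cdot\G b_k .
\]

\begin{lemma}\label{coupling}
We have ${\mathcal A}\ge\gamma/2$, and $G_{\T\setminus S}\le\G\le2G_{\T\setminus S}$ entrywise. Furthermore:
\begin{itemize}
\item[i.] $h_j(x)\le L^C\epsilon^{|x-x_j|/8}$ for $j\le4$, and $h_j(x)\le C\epsilon^{(1-9\eta)|x-x_j|}+O(L^{-\infty})$ for $j\le3$;
\item[ii.] $J_{12}\asymp L^{-2-20\beta}$, $J_{13}\asymp L^{-2-21\beta}$ and $J_{23}\prec J_{13}$;
\item[iii.] $J_{34}\le C(J_{14}+J_{24})$ and $J_{14}+J_{24}\ge\epsilon^{L/600}$.
\end{itemize}
\end{lemma}

\begin{proof}
Write $G=G_{\T\setminus S}$. By Lemma \ref{form}, $G(x,x)\le\varkappa(x)$ and $\sum_{x\notin S}U_0(x)\varkappa(x)\le\frac12$. Hence ${\mathcal A}\ge\frac12(H_{\T\setminus S}-E)\ge\gamma/2$. The quantity $G(x,x')-G(x,y)G(y,x')/G(y,y)$ is the Green function with $y$ removed, so it is non-negative. Therefore $GU_0G\le\frac12G$ entrywise, and the Neumann series gives $G\le\G\le2G$.

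The first bound in i follows from $G\le G_{\T\setminus\{x_4\}}$ and Lemma \ref{good}.i. For the second one let $\varphi=G_B(\cdot,x_j)/G_B(x_j,x_j)$. On $\T\setminus S$ we have $(H_{\T\setminus S}-E)\varphi\ge b_j-O(L^{-\infty})$, so $Gb_j\le\varphi+O(L^{-\infty})$, and (\ref{GB}) applies. Statement ii follows from i and from (\ref{path}) applied along the axis.

Let $J^0_{jk}=b_j\cdot Gb_k\in[J_{jk}/2,J_{jk}]$. Outside $S$ we have $\psi=\sum_k\psi(x_k)Gb_k$. The eigenvalue equation at $x_j$, $j\le3$, then reads
\[
(V(x_j)+O(\epsilon))\psi(x_j)=\sum_{k\ne j}J^0_{jk}\psi(x_k).
\]
For $j=3$ it gives $J_{34}\psi(x_4)\le C\psi(x_3)$. The maximum of $\psi$ on $\{x_1,x_2,x_3\}$ is attained for some $j\le2$, and for this $j$ the equation and ii give $\psi(x_j)\le CJ_{j4}\psi(x_4)$. This proves the first part of iii. The second part follows from the first and from (\ref{path}), applied to a shortest path from $x_4$ to $\{x_1,x_2,x_3\}$.
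\end{proof}

For $j,l\le3$ let $k_{jl}=2J_{jl}Q_j(x_j)Q_l(x_l)$. The scales of the problem are
\begin{equation}\label{scales}
\lambda=\Big(\frac{k_{12}}{m_1}+\frac{k_{12}}{m_2}\Big)^{1/2}\asymp L^{-1-10\beta},\qquad\mu=\frac{k_{13}+k_{23}}{k_{12}}\asymp L^{-\beta},
\end{equation}
so that $L\lambda\asymp\mu^{10}$, together with
\[
\varrho=\lambda^{1/2}\mu^2,\qquad g=\epsilon^{L/20000},\qquad\delta=\epsilon^{L/20}.
\]

\begin{remark}\label{overlap}
The product of two of the functions $Q_j,R_j,h_j$ with different indices $j\le3$ is $\tO(\lambda^2)$ in $\ell^1$. It is $\tO(\mu\lambda^2)$ if one index is $3$. The product of any of them, or of $1_B$, with $\psi$, $\psi_1$ or $h_4$ is $O(L^{-\infty}g)$.
\end{remark}

\section{Fixed point argument for the slow manifold}\label{S4}

We regard $\ell^2(\T)$ as a real space with symplectic form $\Omega(u,v)=\langle iu,v\rangle$. On $\T$, the equation for $v=e^{iEt}u$ is
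\begin{equation}\label{torus}
\dot v=X(v):=-i[(H-E)v-|v|^2v],
\end{equation}
with Hamiltonian ${\mathcal H}(v)=\frac12\q(v)-\frac14\sum|v|^4$. The slow variables are
\[
a=(\theta,n,\zeta)\in\OO:=\R^3\times[-10,10]^3\times\{|\zeta|\le2\}\subset\R^8 .
\]
With $z=\varrho\zeta\in{\mathbb C}$, we define $\Psi(a)=\sum_{j\le4}\Psi_j$, where
\[
\Psi_j=e^{i\theta_j}(Q_j+\lambda n_jR_j)\quad(j\le3),\qquad\Psi_4=z\psi+|z|^2z\psi_1 .
\]

\begin{definition}
A function on $\OO$ is \emph{analytic} if it extends holomorphically to the complex $r$-neighborhood of $\OO$, for some $r\asymp1$. Unless $a$ is declared real, estimates on analytic functions hold on such a neighborhood.
\end{definition}

A function and its complex conjugate are extended separately, and $r$ may be reduced finitely many times. By Cauchy's inequality, an estimate $\tO(h)$ with $h$ constant passes to the derivatives.

The fast variables belong to
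\[
Y=\{y:\ y(x_1)=y(x_2)=y(x_3)=\psi\cdot y=0\}.
\]
Let ${\mathcal T}_\theta$ be the real span of $ie^{i\theta_j}Q_j$, $e^{i\theta_j}R_j$ ($j\le3$), $\psi$ and $i\psi$. By Lemma \ref{breather} and Remark \ref{overlap}, ${\mathcal T}_\theta$ is symplectic and complementary to $Y$. Let $\pi_\theta$ and $\Pi_\theta$ be the projections along ${\mathcal T}_\theta$ onto $Y$ and onto the $\Omega$-orthogonal complement of ${\mathcal T}_\theta$; both are uniformly bounded. Set
\[
\Phi_\theta=\sum_{j\le3}e^{i\theta_j}Q_j,\qquad\LL_\theta=DX(\Phi_\theta),\qquad A_0=\pi_\theta\LL_\theta\Pi_\theta|_Y .
\]
By Lemma \ref{breather}, $\LL_\theta$ maps ${\mathcal T}_\theta$ into itself up to $\tO(\lambda^2)$. Thus $\pi_\theta\LL_\theta|_Y=A_0+\tO(\lambda^2)$.

\begin{lemma}\label{coercive}
For real $\theta$, ${\mathfrak s}(y,y')=\Omega(\Pi_\theta A_0y,\Pi_\theta y')$ is a scalar product on $Y$, and ${\mathfrak s}(y,y)\asymp\|y\|^2$. The operator $A_0$ is skew-adjoint for ${\mathfrak s}$, and $A_0^{-1}$ is analytic and $\tO(1)$.
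\end{lemma}

\begin{proof}
The form ${\mathfrak s}(y,y')=\Omega(\LL_\theta\Pi_\theta y,\Pi_\theta y')$ is the Hessian of ${\mathcal H}$ at $\Phi_\theta$, evaluated on $\Pi_\theta y$ and $\Pi_\theta y'$. So it is symmetric, and with $\rho=\Pi_\theta y$
\[
{\mathfrak s}(y,y)\ge\q(\rho)-3\sum|\Phi_\theta|^2|\rho|^2 .
\]
The orthogonality conditions are
\[
\psi\cdot\rho=0,\qquad\mathrm{Re}(e^{-i\theta_j}Q_j\cdot\rho)=\mathrm{Im}(e^{-i\theta_j}R_j\cdot\rho)=0 .
\]
They imply $|\rho(x_j)|^2\le C\sum_{x\ne x_j}\epsilon^{|x-x_j|/2}|\rho(x)|^2$. By Lemma \ref{form}, $3\sum|\Phi_\theta|^2|\rho|^2\le C\epsilon^{1/4}\q(\rho)$. Hence ${\mathfrak s}(y,y)\ge\frac12\gamma\|\rho\|^2\ge c\gamma\|y\|^2$, which also gives $\|A_0y\|\ge c\gamma\|y\|$. The bound on $A_0^{-1}$ extends to complex $\theta$ by a Neumann series. Finally ${\mathfrak s}(y,A_0y')=\Omega(\Pi_\theta A_0y,\Pi_\theta A_0y')$ is antisymmetric.
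\end{proof}

The next lemma is a version of the usual iteration for exponentially accurate slow manifolds \cite{Ne,Ma,KW}.

\begin{lemma}\label{slave}
Let $y$ range in a finite-dimensional normed space. Let the linear operator $A(a)$ and the maps $f(a,y)$, ${\mathcal R}(a,y)$ be analytic, and holomorphic in $\|y\|<1$. Assume that
\[
A,\,A^{-1}\prec1,\qquad f\prec\lambda+\|y\|,\qquad{\mathcal R}\prec\lambda+\|y\|^2 .
\]
Then there is an analytic $\Gamma\prec\lambda$ such that $D\Gamma\,f(a,\Gamma)-A\Gamma-{\mathcal R}(a,\Gamma)$ is negligible.
\end{lemma}

\begin{proof}
Let $\Gamma_0=0$ and $\Gamma_{k+1}=A^{-1}[D\Gamma_kf(a,\Gamma_k)-{\mathcal R}(a,\Gamma_k)]$ for $k\le L$. Let $|\cdot|_k$ be the supremum norm on the neighborhood of radius $r(1-k/(4L))$. We have $|\Gamma_1|_1\prec\lambda$.

Suppose that $|\Gamma_l|_l\le2|\Gamma_1|_1$ for $l\le k$. For such values of $y$, Cauchy's inequality gives $\partial_yf\prec1$ and $\partial_y{\mathcal R}\prec\lambda^{1/2}$. A derivative in $a$ costs a factor $\tO(L)$. Hence
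\[
|\Gamma_{k+1}-\Gamma_k|_{k+1}\le\tO(L\lambda+\lambda^{1/2})\,|\Gamma_k-\Gamma_{k-1}|_k\le L^{-\beta}|\Gamma_k-\Gamma_{k-1}|_k .
\]
This closes the induction. For $\Gamma=\Gamma_L$ the defect is $A(\Gamma_{L+1}-\Gamma_L)=O(L^{-\beta L})$.
\end{proof}

\begin{theorem}\label{manifold}
There are an analytic map $v_*=\Psi+\tO(\lambda^2)$, with $v_*-\Psi\in Y$, and an analytic vector field $f_*\prec\lambda$ on $\OO$ with the following property. If $\D$ is the derivative along $f_*$, then $X(v_*)-\D v_*$ is negligible, and $\D\theta_j=\lambda n_j+\tO(\lambda^2)$.
\end{theorem}

\begin{proof}
The equations for $Q_j$, $R_j$, $\psi_1$ and Remark \ref{overlap} give
\[
X(\Psi)=D\Psi\,f_0+\tO(\lambda^2),\qquad f_0=(\lambda n,\,0,\,i(\psi\cdot\psi^3)|z|^2\zeta).
\]
Also $DX(\Psi+\lambda y)=\LL_\theta+\tO(\lambda)$ for $\|y\|\le1$, because $\Psi_4^2\prec\lambda$ and $\Phi_\theta\Psi_4=O(g)$. For $v=\Psi(a)+\lambda y$ with $y\in Y$, equation (\ref{torus}) becomes
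\begin{equation}\label{split}
D\Psi(\dot a-f_0)+\lambda\dot y=\lambda\LL_\theta y+\tO(\lambda^2).
\end{equation}
The vectors $\partial_\theta\Psi$, $\lambda^{-1}\partial_n\Psi$, $\varrho^{-1}\partial_\zeta\Psi$ differ by $\tO(\lambda)$ from the basis of ${\mathcal T}_\theta$. Hence (\ref{split}) is equivalent to
\[
\dot a=f(a,y),\qquad\dot y=A_0y+{\mathcal R}(a,y),
\]
with $f\prec\lambda+\|y\|$ and ${\mathcal R}\prec\lambda$. We take $\Gamma$ from Lemma \ref{slave} and set $v_*=\Psi+\lambda\Gamma$ and $f_*=f(a,\Gamma)$. The formula for $\D\theta_j$ follows from (\ref{split}) with $y=\Gamma$.
\end{proof}

\section{Construction of the four-mode equations}\label{S5}

The current towards $x_4$ is exponentially small, so we need it with a small \emph{relative} error. To this end we split $v_*$ into the responses to its four values $v_j=v_*(x_j)$.

\begin{lemma}\label{decomp}
There are analytic $w_1,\dots,w_4$ such that $v_*-\sum w_j$ is negligible, $w_j=v_j\delta_{x_j}$ on $S$, and
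\begin{equation}\label{rel}
|w_j(x)-v_jh_j(x)|\prec\mu^{10}h_j(x),\qquad x\in\T .
\end{equation}
Up to negligible terms, $w_j$ and $N_j=\bar w_j\cdot w_j$ satisfy
\begin{align}
i\D w_j&=(H-E-|v_*|^2)w_j+\sum_{k\ne j}\big[(b_k\cdot w_j)\delta_{x_k}-(b_j\cdot w_k)\delta_{x_j}\big],\label{eqw}\\
\D N_j&=-2\sum_{k\ne j}\mathrm{Im}(\bar v_j\,b_j\cdot w_k).\label{flux}
\end{align}
\end{lemma}

\begin{proof}
Let $W=|v_*|^2-U_0\prec\lambda$ and ${\mathcal K}=\G(i\D+W)$. By Theorem \ref{manifold}, outside $S$ we have $v_*={\mathcal K}v_*+\sum_jv_j\G b_j$, up to a negligible term. Outside $S$ we set
\[
w_j=\sum_{k=0}^{L-1}{\mathcal K}^k(v_j\G b_j).
\]
Apply Cauchy's inequality $k$ times, each time with a loss of radius $r/(2k)$. Since $\G$ has non-negative entries, a pointwise bound $|\varphi(a,x)|\le F(x)$ gives
\begin{equation}\label{Kk}
|{\mathcal K}^k\varphi|\le(L^{C\eta}\lambda)^k\,k!\,\G^kF
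\end{equation}
on the neighborhood of half radius. Since $\G\prec1$ and $L\lambda\prec\mu^{10}$, the operators ${\mathcal K}^k$, $k\le L$, are uniformly bounded and ${\mathcal K}^L$ is negligible. Hence $v_*-\sum w_j$ is negligible and (\ref{eqw}) holds outside $S$. At $x_j$, (\ref{eqw}) is the equation for $v_*$, and at the other points of $S$ both sides vanish. Formula (\ref{flux}) follows from (\ref{eqw}).

It remains to prove (\ref{rel}). The matrix $e^{-s{\mathcal A}}$ has non-negative entries, so the numbers
\[
F_k(x):=k!\,(\G^{k+1}b_j)(x)=\int_0^\infty s^k(e^{-s{\mathcal A}}b_j)(x)\,ds
\]
are the moments of a positive measure. By H\"older's inequality $F_k\le F_0^{1-k/L}F_L^{k/L}$ for $k\le L$, and $F_L\le L!\,(2/\gamma)^{L+1}$. If $x$ is not connected to a neighbor of $x_j$ in $\T\setminus S$, all the $F_k(x)$ vanish. Otherwise there is a connecting path of length at most $CL$, and $F_0(x)\ge e^{-CL}$ by (\ref{path}). In both cases $F_k\le(L^{1+C\eta})^kF_0$. Since $F_0=h_j$ outside $S$, summing (\ref{Kk}) over $k\ge1$ gives (\ref{rel}).
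\end{proof}

\begin{lemma}\label{core}
For $j\le3$ let $\omega_j=(N_j-\|Q_j\|^2)/(m_j\lambda)$. Then $\omega_j=n_j+\tO(\lambda)$, and
\[
\lambda^{-1}\D\theta_j=\omega_j+\tO(\lambda),\qquad\lambda^{-1}m_j\D\omega_j=\sum_{l\le3,\,l\ne j}\frac{k_{jl}}{\lambda^2}\sin(\theta_j-\theta_l)+\tO(\mu^{10}).
\]
If $a$ is real and $\theta_1-\theta_2=O(\mu)$ modulo $2\pi$, then, up to additive constants,
\begin{equation}\label{cons}
\|v_*\|^2=\lambda\sum_{j\le3}m_j\omega_j+\tO(\mu\lambda),\qquad{\mathcal H}(v_*)=-\frac{\lambda^2}4\sum_{j\le3}m_j\omega_j^2+\tO(\mu\lambda^2).
\end{equation}
\end{lemma}

\begin{proof}
We have $\sum w_k=\sum\Psi_k+\tO(\lambda^2)$. Pairing this with $w_j$ and with $\Psi_j$, and using (\ref{rel}) and Remark \ref{overlap}, we find that $N_j$, $\langle w_j,\Psi_j\rangle$ and $\langle\Psi_j,\Psi_j\rangle$ agree up to $\tO(\lambda^2)$. This proves the first claim. The differential equations follow from Theorem \ref{manifold} and (\ref{flux}), because
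\begin{equation}\label{bw}
b_j\cdot w_k=J_{jk}(v_k+\tO(\mu^{10})),\qquad v_l=e^{i\theta_l}Q_l(x_l)+\tO(\lambda)\quad(l\le3),
\end{equation}
and $J_{j4}=O(g)$ for $j\le3$.

The formula for the mass is immediate. Since $X(\Psi)\prec\lambda$, we have ${\mathcal H}(v_*)={\mathcal H}(\Psi)+\tO(\lambda^3)$. By Lemma \ref{breather}, ${\mathcal H}(\Psi_j)={\mathcal H}(Q_j)-\frac14m_j\lambda^2n_j^2+O(\lambda^3)$ for $j\le3$, while ${\mathcal H}(\Psi_4)\prec\varrho^4$. The interaction terms which contain $\Psi_3$ or $\Psi_4$ are $\tO(\mu\lambda^2)$. The interaction of $\Psi_1$ and $\Psi_2$ is a function of $(\theta_1-\theta_2,\lambda n_1,\lambda n_2)$ with gradient $\tO(\lambda^2)$, so here it is constant up to $\tO(\mu\lambda^2)$.
\end{proof}

\begin{lemma}\label{target}
Let $a$ be real and $|z|\ge g^{1/2}$. Then
\[
w_4=z\psi+\tO(\mu^3|z|),\qquad|\D z|+|D_a(\D z)|\prec\lambda\mu^4|z|,
\]
and
\begin{equation}\label{gain}
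\lambda^{-1}\D\sqrt{N_4}=\Upsilon\Big[\sum_{j\le3}c_j\sin(\arg z-\theta_j)+O(\mu)\Big].
\end{equation}
Here $\Upsilon\ge\epsilon^{L/500}$ and $c_j\ge0$ are independent of $a$, with $c_1+c_2=1$ and $c_3\le C$.
\end{lemma}

\begin{proof}
By Remark \ref{overlap}, the analytic functions $z$, $\psi\cdot v_*$ and $\psi\cdot w_4$ agree up to $O(g)$. The orbit of $f_*$ through $a$ stays in the domain of analyticity for complex times $|t|\le t_0=L\mu^{-8}$. Let $w(t)$ be $w_4$ along this orbit; $z$ denotes the value at $t=0$. Outside $B$ we have $|v_*|^2\prec\varrho^2$, so (\ref{eqw}) gives
\begin{equation}\label{wlin}
\|i\dot w-(H-E)w\|\le\lambda\|w\|+g .
\end{equation}
Let $M=\max_{|t|\le t_0}e^{-\mu^3|t|}\|w(t)\|$. For $|t|\le t_0-\mu^{-3}$, Cauchy's inequality gives $\|\dot w\|\le e\mu^3Me^{\mu^3|t|}$. We bound the component of $w$ orthogonal to $\psi$ by (\ref{wlin}) and the gap $\gamma$. For the other component we integrate $|\psi\cdot\dot w|\le\lambda\|w\|+g$. The result is
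\[
\|w(t)-z\psi\|\le\tO(\mu^3)Me^{\mu^3|t|}+L^Cg .
\]
On the rest of the disc $e^{-\mu^3|t|}\|w\|$ is negligible. Hence $M\le2|z|$, and $t=0$ gives the first claim.

Next, $\D z=i\psi\cdot(|v_*|^2v_*)+O(g)$ as analytic functions. At the point $a$ the first claim gives $\sum\psi|v_*|^l\le C|z|^l+g$ for $l=2,3$. Moreover $\psi|D_av_*|\prec\varrho$ pointwise. Thus $|\D z|+|D_a(\D z)|\prec\varrho|z|^2+g\prec\varrho^2|z|$.

Finally, the first claim and $\psi(x_4)\asymp1$ give $v_4=\psi(x_4)\sqrt{N_4}\,e^{i\arg z}(1+O(\mu))$. Now (\ref{gain}) follows from (\ref{flux}), (\ref{bw}) and Lemma \ref{coupling}.iii, with $\Upsilon c_j=J_{j4}Q_j(x_j)\psi(x_4)/\lambda$.
\end{proof}

\section{Stability of the slow manifold}\label{S6}

Let $\LL_*=DX(v_*)$. Let $\pi_*$ and $\Pi_*$ be the projections along the range of $Dv_*$ onto $Y$ and onto the $\Omega$-orthogonal complement of this range. These three operators differ by $\tO(\lambda)$ from $\LL_\theta$, $\pi_\theta$, $\Pi_\theta$. The motion normal to the manifold is governed by
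\[
A_1=\pi_*\LL_*|_Y=A_0+\tO(\lambda).
\]
We control it by a positive adiabatic invariant, in the spirit of \cite{Nen,BH}.

\begin{lemma}\label{linear}
Let $a(t)\in\OO$ satisfy $|\dot a-f_*(a)|\le\delta^{1/3}$ on an interval of length at most $\delta^{-1/10}$. Then the propagator of $\dot\rho=A_1(a(t))\rho$ is $\tO(1)$ on this interval.
\end{lemma}

\begin{proof}
Let $\J_0=A_0|A_0|^{-1}$, where the modulus refers to ${\mathfrak s}$. Then $\J_0^2=-1$ and, for real $\theta$,
\begin{equation}\label{pos}
\Omega(\Pi_\theta\J_0\rho,\Pi_\theta\rho)={\mathfrak s}(|A_0|^{-1}\rho,\rho)\asymp\|\rho\|^2 .
\end{equation}
Writing $\J_0$ by means of the Riesz projections of $A_0$, we see that it is analytic and $\tO(1)$. We look for $\J=\J_0+y$ such that
\begin{equation}\label{Jeq}
\D\J=[A_1,\J]+\J+\J^3 .
\end{equation}
This has the form $\D y=Ay+{\mathcal R}$, with ${\mathcal R}\prec\lambda+\|y\|^2$ and $Ay=[A_0,y]-y+\J_0y\J_0$. If $y$ commutes with $\J_0$, then $Ay=[A_0,y]-2y$. If $y$ anticommutes with $\J_0$, then $Ay=\J_0(|A_0|y+y|A_0|)$. For real $\theta$ the inverses of these two maps are
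\[
y\mapsto-\int_0^\infty e^{-2s}e^{sA_0}ye^{-sA_0}ds,\qquad y\mapsto-\int_0^\infty e^{-s|A_0|}\J_0y\,e^{-s|A_0|}ds .
\]
So $A^{-1}\prec1$, also for complex $\theta$ by a Neumann series. Lemma \ref{slave}, with $f=f_*$, gives $\J=\J_0+\tO(\lambda)$ which solves (\ref{Jeq}) up to a negligible term.

Up to a negligible term, $W=\J^2+1\prec\lambda$ solves $[A_1,W]-2W=\D W-2W^2$. The left side has an inverse of size $\tO(1)$, by the first integral above. Reducing the radius $L$ times, as in Lemma \ref{slave}, we gain a factor $L^{-\beta}$ each time. So $W$ is negligible, and hence so is $\D\J-[A_1,\J]$.

We claim that $Z=\D\Pi_*-[\LL_*,\Pi_*]$ is negligible too. Differentiating the equation of Theorem \ref{manifold} in $a$, we find that $\LL_*Dv_*-\D(Dv_*)-Dv_*Df_*$ is negligible. Since $\Pi_*Dv_*=0$, it follows that $ZDv_*$, and thus $Z(1-\Pi_*)$, is negligible. The same holds for $(1-\Pi_*)Z$, because $Z$ is symmetric for $\Omega$. Finally $\Pi_*^2=\Pi_*$ gives $\Pi_*Z\Pi_*=0$. The claim is proved.

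Now let $\dot\rho=A_1\rho$. Since $\Pi_*A_1=\Pi_*\LL_*$ on $Y$, both $\Pi_*\rho$ and $\Pi_*\J\rho$ solve $\dot y=\LL_*y+O(L^C\delta^{1/3}\|\rho\|)$. The operator $\LL_*$ is Hamiltonian. Therefore ${\mathcal N}=\Omega(\Pi_*\J\rho,\Pi_*\rho)$ satisfies $|\dot{\mathcal N}|\le L^C\delta^{1/3}\|\rho\|^2$. By (\ref{pos}), ${\mathcal N}\asymp\|\rho\|^2$, and Gronwall's inequality concludes the proof.
\end{proof}

We now go back to the infinite lattice. Let $\Lambda'=[-L/2,L/2]^d\cap\Z^d$.

\begin{theorem}\label{valid}
Let $a_0(\xi)$ be a smooth curve in $\OO$, at distance at least $1$ from its boundary, with $|\partial_\xi a_0|\le C$. Let $u$ solve (\ref{NLS}) on $\Z^d$ with datum $1_{\Lambda'}v_*(a_0(\xi))$. There is a smooth $a(t,\xi)$, with $a(0,\cdot)=a_0+O(\delta^{1/2})$ in $C^1$, such that
\[
\|e^{iEt}u-v_*(a)\|\le2\delta^{1/2},\qquad\dot a=f_*(a)+e,
\]
\[
|e(t)|\le\delta^{1/3},\qquad|\partial_\xi e(t)|\le\delta^{1/3}\sup_{0\le t'\le t}|\partial_\xi a(t')|,
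\]
as long as $0\le t\le\delta^{-1/10}$ and $a$ stays in $\OO$.
\end{theorem}

\begin{proof}
Let $1_o$ be the indicator of $\{\max_i|x^{(i)}|\ge L\}$, where $x^{(i)}$ are the coordinates of $x$. By Lemma \ref{decomp}, Lemma \ref{coupling}.i and Lemma \ref{good}.i,
\begin{equation}\label{tails}
1_{\T\setminus\Lambda'}v_*=O(L^{-\infty}\delta),\qquad\sup_t\|1_oe^{-itH}1_{\Lambda'}\|\le\delta ,
\end{equation}
where the first bound is analytic.

The restriction $v$ of $e^{iEt}u$ to $\Lambda$ solves $\dot v=X(v)+e_1$, where $e_1$ is a bounded linear function of $1_ou$. Write $v=v_*(a)+\rho$ with $\rho\in Y$. This determines $a$ smoothly, because the map from $a$ to $(v_1,v_2,v_3,\psi\cdot v_*)$ is a local diffeomorphism whose inverse has derivatives $O(L^C)$. By (\ref{tails}), $a(0)-a_0$ and $\rho(0)$ are $O(\delta)$, with $\xi$-derivatives $O(\delta|\partial_\xi a_0|)$. Projecting the equation on the range of $Dv_*$ and on $Y$, we get $\dot a=f_*(a)+e$ and $\dot\rho=A_1(a)\rho+e_2$, where, up to negligible terms,
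\[
|e|\le L^C(\|\rho\|+\|1_ou\|),\qquad\|e_2\|\le L^C(\|\rho\|^2+\|1_ou\|).
\]

Assume that $\|\rho\|+\|1_ou\|\le\delta^{1/2}$ up to time $t$. Then $|e|\le\delta^{1/3}$, and $u$ is $O(\delta^{1/2})$ outside $\Lambda'$. Duhamel's formula and (\ref{tails}) give $\|1_ou\|\le C(1+t)\delta$. Lemma \ref{linear} then gives $\|\rho\|\le L^C(1+t)^2\delta\le L^C\delta^{4/5}$. This improves the assumption, which therefore holds throughout.

Let $|\cdot|_t$ be the supremum of the norm over $[0,t]$. Differentiating the same equations in $\xi$, we obtain
\begin{align*}
|1_o\partial_\xi u|_t&\le C(1+t)\delta\,\big(L^C|\partial_\xi a|_t+|\partial_\xi\rho|_t+|1_o\partial_\xi u|_t\big),\\
|\partial_\xi\rho|_t&\le L^C(1+t)\big(\delta^{1/2}|\partial_\xi a|_t+\delta^{1/2}|\partial_\xi\rho|_t+|1_o\partial_\xi u|_t\big).
\end{align*}
Hence both left sides, and therefore $|\partial_\xi e|_t$, are at most $L^C\delta^{2/5}|\partial_\xi a|_t$.
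\end{proof}

\section{Pendulum limit of the four-mode equations}\label{S7}

\subsection{The reduced system}
A prime denotes the derivative in the slow time $s=\lambda t$. Let $\alpha_j=m_j/(m_1+m_2)$ for $j=1,2$, and $\alpha=2\pi\alpha_2$. By Lemma \ref{breather}, $|\alpha-\pi|\le1/100$. We set
\[
q=\theta_1-\theta_2,\quad P=\omega_1-\omega_2,\quad\Theta=\alpha_1\theta_1+\alpha_2\theta_2,\quad\omega=\alpha_1\omega_1+\alpha_2\omega_2,
\]
\[
\chi=\Theta-\theta_3,\qquad\phi=\Theta-\arg z,
\]
where all angles are lifted continuously to $\R$. Let
\[
\U(q,\chi)=\frac{k_{13}\cos(\chi+\alpha_2q)+k_{23}\cos(\chi-\alpha_1q)}{k_{13}+k_{23}} .
\]
Then $\U(q+2\pi,\chi)=\U(q,\chi+\alpha)$, so that $\U(2\pi k,\chi)=\cos(\chi+k\alpha)$.

Let $\nu=\mu^{1/10}$, and let $r_0>0$ be a small absolute constant. We apply Theorem \ref{valid} to the curve
\begin{equation}\label{data}
\theta=(\alpha_2\xi,-\alpha_1\xi,0),\quad n=(\nu,\nu,-\sqrt\nu),\quad z=-g^{1/4},\quad\xi\in I_0=[-\tfrac{r_0}2,\tfrac{r_0}2].
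\end{equation}
As long as that theorem applies and $|z|\ge g^{1/2}$, Lemmas \ref{core} and \ref{target} give
\begin{equation}\label{red}
\begin{gathered}
q'=P,\qquad P'=\sin q-\mu\U_q,\qquad\Theta'=\omega,\qquad\theta_3'=\omega_3,\\
\omega'=-C_1\mu\U_\chi,\qquad\omega_3'=C_2\mu\U_\chi,\qquad(\log z)'=0,
\end{gathered}
\end{equation}
up to remainders $O(\mu^2)$, with bounded constants $C_1$, $C_2$. The $\xi$-derivatives of the remainders are $O(\mu^2K(s))$, where
\[
\Delta^h=\partial_\xi(q,P),\qquad\Delta^c=\partial_\xi(\Theta,\theta_3,\mu^{-1/2}\omega,\mu^{-1/2}\omega_3,\log z),
\]
and $K(s)=\sup_{[0,s]}(|\Delta^h|+|\Delta^c|)$. Moreover $(\sqrt{N_4})'$ is given by the right side of (\ref{gain}), because $L^C\delta^{1/3}g^{-1/2}\ll\mu\epsilon^{L/500}$. In this section we assume that these equations hold on the time intervals considered; this is checked in \S\ref{S8}.

Let $h=P^2/2+\cos q-1$ and $F=h+\mu\U$. With a remainder of the same kind,
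\begin{equation}\label{Fdot}
F'=\mu\U_\chi\,(\omega-\omega_3)+O(\mu^2).
\end{equation}

Near the saddle $(2\pi k,0)$ we use the coordinates $q_\pm=P\pm(q-2\pi k)$ and the box $\BB_k=\{|q_+|,|q_-|\le r_0\}$. In $\BB_k$ the pair $(y_+,y_-)=(q_+,q_-)$ satisfies
\begin{equation}\label{hyp}
y_\pm'=\pm y_\pm+O(r_0^2|y|+\sigma)
\end{equation}
with $\sigma=\mu$. The pair $\partial_\xi(q_+,q_-)$ satisfies (\ref{hyp}) with $\sigma=\mu K$. Thus an orbit can leave $\BB_k$ only through the faces $q_+=\pm r_0$, which it crosses transversally. If (\ref{hyp}) holds on $[s^-,s^+]$ with $\sigma$ constant, variation of constants gives
\begin{equation}\label{dich}
|y(s)|\le C\big(e^{-(s-s^-)/2}|y_-(s^-)|+e^{-(s^+-s)/2}|y_+(s^+)|+\sigma\big).
\end{equation}

\subsection{Turns of the pendulum}

\begin{definition}
Let $s_0=0$. The $k$-th \emph{visit} of an orbit is \emph{long} if the orbit enters $\BB_k$ at a time $s_k+O(1)$ (at time $0$ if $k=0$) and first leaves it through the face $q_+=r_0$, at a time $s_{k+1}\in s_k+[2/\nu,4/\nu]$. We set
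\[
\chi_k=\chi(s_k)+k\alpha,\qquad\phi_k=\phi(s_k)+k\alpha,\qquad K_k=K(s_k).
\]
\end{definition}

Let $T=\log^2L$. By (\ref{dich}), if the $k$-th visit is long then $q_\pm=O(\mu)$ on $[s_k+T,s_{k+1}-T]$. In the next two lemmas we assume that $k\ge1$, that the visits $0,\dots,k-1$ are long, and that on $[0,s_k]$
\begin{equation}\label{vel}
|\omega-\nu|+|\omega_3+\sqrt\nu|\le\mu^{4/5}.
\end{equation}
All the estimates are uniform in $k$.

\begin{lemma}\label{turn}
The orbit enters $\BB_k$ transversally at a time $s_k+O(1)$. Moreover:
\begin{itemize}
\item[i.] if $\chi_k\equiv\pi$ (respectively $\chi_k\equiv0$) modulo $2\pi$, it leaves $\BB_k$ before $s_k+3T$, through $q_+=r_0$ (respectively $q_+=-r_0$);
\item[ii.] if the $k$-th visit is long, then $\cos(\chi_k-\alpha)-\cos\chi_k=o(1)$.
\end{itemize}
\end{lemma}

\begin{proof}
For $|s-s_k|\le3T$, $\chi$ varies by $o(1)$, and $F$ varies by $o(\mu)$ because of (\ref{Fdot}). Evaluating at $s_k-T$, we get $F=\mu\cos(\chi_k-\alpha)+o(\mu)$ on this interval. In particular $h=O(\mu)$. So after $s_k$ the orbit follows the upper separatrix, which enters $\BB_k$ transversally in a bounded time. Evaluating $F$ at $s_k+T$ gives ii.

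While the orbit is in $\BB_k$ and $s\le s_k+3T$, we have
\[
h=\mu[\cos(\chi_k-\alpha)-\cos\chi_k+O(r_0)+o(1)].
\]
In the two cases of i this gives $h\ge\mu$ and $h\le-\mu$ respectively. The orbit cannot stay until $s_k+3T$, since (\ref{dich}) would then give $h(s_k+T)=O(\mu^2)$. If $h>0$ then $P$ stays positive, and if $h<0$ then $q-2\pi k$ stays negative. At the exit point $h=O(\mu)$ forces $|q_-|\le r_0/2$, so $P$ and $q-2\pi k$ both have the sign of $q_+$. This proves i.
\end{proof}

The next lemma shows that we can adjust $\chi_k$ while hardly changing $\phi_k$.

\begin{lemma}\label{cone}
We have $\partial_\xi\chi_k\ne0$ and $|\partial_\xi\phi_k|\le C\sqrt\nu\,|\partial_\xi\chi_k|$.
\end{lemma}

\begin{proof}
We show by induction that
\begin{equation}\label{expand}
K_l\ge\mu^{-1/5}K_{l-1},\qquad1\le l\le k .
\end{equation}
We first draw a consequence of (\ref{expand}) for a given $l$. By (\ref{red}), $|(\Delta^c)'|\le C\mu^{1/2}K$. For $\Delta^h$ we use Gronwall's inequality during the turn and (\ref{dich}) in the box. On $[s_{l-1},s_l]$ we obtain
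\begin{equation}\label{conseq}
|\Delta^c|\le C\mu^{1/5}K_l,\qquad|\Delta^h(s)|\le C\big(e^{-(s_l-s)/2}|(\partial_\xi q_+)(s_l)|+\mu^{1/5}K_l\big).
\end{equation}
The supremum $K_l$ is attained on this interval, so $|(\partial_\xi q_+)(s_l)|\ge cK_l$.

If (\ref{expand}) fails for $l=1$, then (\ref{dich}) gives $|\Delta^h|\le C$ on $[0,T]$. Integrating the equation for $\partial_\xi q_+$ backwards from $T$, we get $\partial_\xi q_+(0)=O(r_0^2)+o(1)$. This contradicts (\ref{data}), by which $\partial_\xi q_+(0)=1+o(1)$.

Suppose that (\ref{expand}) holds for $l<k$ and fails for $l+1$, and divide all $\xi$-derivatives by $K_l$. We use (\ref{conseq}) before $s_l$. After $s_l$ we use the same estimates with $K\le\mu^{-1/5}$. For $|s-s_l|\le T$ this gives
\begin{equation}\label{decay}
|\Delta^c|\le C\mu^{1/5},\qquad|\Delta^h|\le C(e^{-|s-s_l|/2}+\mu^{1/5}).
\end{equation}
At the times $s_l\pm T$ the gradient of $F$ is $O(\mu)$, so $\partial_\xi F=O(\mu^{6/5})$ there. Between these times, (\ref{Fdot}) gives
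\[
(\partial_\xi F)'=\mu(\omega-\omega_3)\U_{\chi q}\,\partial_\xi q+O(\mu^{6/5}).
\]
Since $\omega-\omega_3=\mu^{1/20}(1+o(1))$, we conclude that
\begin{equation}\label{mel}
\int_{s_l-T}^{s_l+T}\U_{\chi q}(q,\chi)\,\partial_\xi q\,ds=o(1).
\end{equation}

Let $q_0(s)$ be the separatrix from $2\pi(l-1)$ to $2\pi l$ which leaves $\BB_{l-1}$ at time $s_l$. For bounded $s-s_l$ we have $q=q_0+o(1)$. By (\ref{decay}), every limit of $\partial_\xi q(s_l+\cdot)$ as $L\to\infty$ is a decaying solution of the variational equation along the separatrix. It is not zero, because $|(\partial_\xi q_+)(s_l)|\ge c$. Such solutions are multiples of $q_0'$. Using (\ref{decay}) once more, we get $\partial_\xi q=c_*q_0'+o(1)$ in $L^1(s_l-T,s_l+T)$, with $c\le|c_*|\le C$. The integrand in (\ref{mel}) is therefore a total derivative up to $o(1)$ in $L^1$, and
\[
\sin(\chi_l-\alpha)-\sin\chi_l=o(1).
\]
Together with Lemma \ref{turn}.ii this gives $e^{i\alpha}=1+o(1)$, which is false. So (\ref{expand}) holds.

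Finally, differentiating $q_+(s_k)=r_0$ in $\xi$ gives $|\partial_\xi s_k|\ge cK_k>0$. By (\ref{conseq}) and (\ref{vel}),
\[
\partial_\xi\chi_k=(\nu+\sqrt\nu+O(\mu^{1/5}))\,\partial_\xi s_k,\qquad\partial_\xi\phi_k=(\nu+O(\mu^{1/5}))\,\partial_\xi s_k .
\]
The lemma follows.
\end{proof}

\section{Existence of spreading solutions}\label{S8}

\begin{theorem}\label{main}
Let $d\ge1$, assume Hyp.1 and Hyp.2, and take either sign in (\ref{NLS}). There are $C,c>0$ such that, almost surely, the following holds for infinitely many $x\in\Z^d$. There is a finitely supported $u_0$ with
\[
\|u_0\|^2\le\m,\qquad|u_0(y)|\le|x|^Ce^{-c|y|}\quad\mbox{for all }y\in\Z^d,
\]
such that the solution of (\ref{NLS}) with datum $u_0$ satisfies
\[
|u(t,x)|^2\ge|x|^{-1-15\beta}\qquad\mbox{for some }0<t\le e^{C|x|}.
\]
\end{theorem}

\begin{proof}
Let $V$ be as in Lemma \ref{good}, and consider the data (\ref{data}). We construct nested compact intervals $I_k\subset I_0$ with the following properties.
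\begin{itemize}
\item[(a)] For $\xi\in I_k$ the visits $0,\dots,k-1$ are long, and (\ref{red}) and (\ref{vel}) hold on $[0,s_k]$. Moreover $\sqrt{N_4}(s_k)\ge\sqrt{N_4}(0)+k\Upsilon/\nu$.
\item[(b)] The orbits of the two endpoints of $I_k$ leave $\BB_k$ before $s_k+3T$, through opposite faces.
\item[(c)] On $I_k$ the oscillation of $\chi_k$ is at most $\pi$, that of $\phi_k$ is $O(\sqrt\nu)$, and $\phi_k$ is within $1/50$ of $\pi$ modulo $2\pi$.
\end{itemize}
They hold for $k=0$, by (\ref{data}) and (\ref{hyp}). Suppose that they hold for $k$, and that $|z(s_k)|<\varrho/2$ for all $\xi\in I_k$. We construct $I_{k+1}$.

\emph{Validity of the equations.} By Lemma \ref{target}, $\sqrt{N_4}=|z|(1+o(1))$. So (a) gives $|z(s_k)|\ge g^{1/4}/2$ and $k\le\nu/\Upsilon$. Hence
\begin{equation}\label{time}
\lambda^{-1}(s_k+5/\nu)\le\epsilon^{-L/300}<\delta^{-1/10}.
\end{equation}
In a slow time $5/\nu$ the quantities $h$, $\omega$, $\omega_3$, $\log z$ change by $O(\mu^{9/10})$. By continuity, $a$ stays inside $\OO$ and $|z|\ge g^{1/2}$ up to $s_k+5/\nu$, for every $\xi\in I_k$. Thus the equations of \S\ref{S7} hold up to this time.

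\emph{Choice of the exit time.} Let $\tau(\xi)$ be the minimum of $5/\nu$ and of the time elapsed from $s_k$ until the exit from $\BB_k$. By transversality $\tau$ is continuous. The two subsets of $I_k$ on which $\tau<5/\nu$ and the exit is through a given face are open and disjoint. By (b), each contains an endpoint, where $\tau\le3T$. Hence, starting from one endpoint, $\tau$ runs up to $5/\nu$ while all the exits are through $q_+=r_0$.

By (c) there is a constant $\tau_0$, with $|\nu\tau_0-\pi|\le1/50$, such that $\phi_k+\nu\tau_0=o(1)$ modulo $2\pi$ on $I_k$. Choose a subinterval, with exits through $q_+=r_0$, which $\tau$ maps onto $[\tau_0,\tau_0+20/\sqrt\nu]$. On it the $k$-th visit is long, and
\[
\chi_{k+1}=\chi_k+(\nu+\sqrt\nu)\tau+\alpha+o(1),\qquad\phi_{k+1}\equiv\alpha+o(1)\pmod{2\pi}.
\]
The range of $\chi_{k+1}$ has length at least $20-\pi-o(1)>3\pi$. So there is a further subinterval $I_{k+1}$ which $\chi_{k+1}$ maps onto some $[2\pi l,2\pi l+\pi]$, $l\in\Z$, with endpoints going to endpoints.

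\emph{The velocities.} Mass and energy of $u$ are conserved. We compare them at the times $T$ and $s_k+T$, by means of Theorem \ref{valid} and (\ref{cons}). At both times $P=O(\mu)$. Hence
\[
(m_1+m_2)\omega+m_3\omega_3\qquad\mbox{and}\qquad(m_1+m_2)\omega^2+m_3\omega_3^2
\]
take the same values at these times, up to $\tO(\mu)$. At time $T$ we have $(\omega,\omega_3)=(\nu,-\sqrt\nu)+\tO(\mu)$. It follows that $(\omega-\omega_3)^2=(\nu+\sqrt\nu)^2+\tO(\mu)$ at time $s_k+T$, where $\omega-\omega_3>0$ by (a). Therefore $(\omega,\omega_3)=(\nu,-\sqrt\nu)+O(\mu^{9/10})$ on $[s_k,s_{k+1}]$, with a constant independent of $k$. This proves (\ref{vel}) up to $s_{k+1}$. Lemmas \ref{turn} and \ref{cone} now give (b) and (c) for $k+1$.

\emph{The gain of mass.} On $[s_k+T,s_{k+1}-T]$ and for $j=1,2$,
\[
\theta_j-\arg z\equiv\phi_k+\nu(s-s_k)+o(1)\pmod{2\pi}.
\]
Up to an error $1/50+o(1)$, this phase runs from $-\pi$ to $0$. Hence
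\[
\int_{s_k}^{s_{k+1}}\sin(\arg z-\theta_j)\,ds\ge\frac3{2\nu},\qquad j=1,2 .
\]
For $j=3$ the integral is $O(\nu^{-1/2})$, since the phase has velocity $\sqrt\nu+O(\mu^{4/5})$. By (\ref{gain}), $\sqrt{N_4}$ increases by at least $\Upsilon/\nu$. This proves (a) for $k+1$.

\emph{Conclusion.} By (a) the construction must stop. So for some $k$ and some $\xi\in I_k$ we have $|z(s_k)|\ge\varrho/2$, and $t=s_k/\lambda\le\epsilon^{-L/300}$ by (\ref{time}) at the previous step. Theorem \ref{valid}, Lemma \ref{target} and (\ref{scales}) give
\[
|u(t,x_4)|^2\ge c\,\psi(x_4)^2\lambda\mu^4\ge L^{-1-14\beta-C\eta}.
\]
The datum is supported in $\Lambda'$. Its mass is $\sum_{j\le3}V(x_j)+O(\epsilon^\eta)+o(1)\le\m$. By (\ref{rel}) and Lemma \ref{coupling}.i, $|w_j(y)|\le L^C\epsilon^{|y|/8}$ for $j\le3$. By Lemma \ref{target}, initially $\|w_4\|\le2g^{1/4}$. Hence $|u_0(y)|\le L^Ce^{-c|y|}$. Since $|x_4|$ is comparable to $L$, the site $x=x_4$ has the required properties.

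The event of Lemma \ref{good} occurs for infinitely many $L$ with probability at least $c_0$. By ergodicity, almost surely this happens for some translate of $V$. A fixed translation does not affect the conclusions for large $L$, after an increase of $C$. The theorem is proved.
\end{proof}

\begin{remark}
Let $p>1+15\beta$; the value $p=2$ is always allowed. The solutions of Theorem \ref{main} satisfy
\[
M_p(u_0)\le C_p(\log|x|)^p,\qquad M_p(u(t))\ge|x|^{p-1-15\beta}.
\]
Hence $M_p(u(t))\to\infty$ and $M_p(u(t))\ge\exp(c_pM_p(u_0)^{1/p})$ along this sequence of solutions. So (\ref{DL}) fails for solutions of mass at most $\m$, even if its right side is replaced by a polynomial in $M_p(u(0))$. Under the linear evolution the same data have amplitude at most $e^{-c|x|}$ at $x$ for all times, by Lemma \ref{good}.i.
\end{remark}

\appendix

\section{Proof of Lemma \ref{good}}

Property i holds with probability $1-o(1)$, by (\ref{EC}), Markov's inequality and a union bound. Since $\inf\sigma(H)=0$ almost surely, $E\to0$ in probability.

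We turn to ii. For $x\in\T$ consider the events
\[
{\mathcal E}_x=\{H_{\T\setminus\{x\}}\ge E+\gamma\},\qquad{\mathcal E}'_x=\{V(x)\psi(x)^2\ge2\gamma\}.
\]
Suppose that ${\mathcal E}'_x$ holds, and replace $V(x)$ by $V(x)/2$. By the variational principle $E$ decreases by at least $\gamma$, while $H_{\T\setminus\{x\}}$ is unchanged. So the new potential belongs to ${\mathcal E}_x$. Moreover $\psi(x)^2=\partial E/\partial V(x)$ does not decrease, because $E$ is concave in $V(x)$. A change of variables and Hyp.1 give
\begin{equation}\label{resample}
\E[\psi(x)^21_{{\mathcal E}_x}]\ge c\,\E[\psi(x)^21_{{\mathcal E}'_x}],
\end{equation}
where $c$ depends only on the density.

We claim that $\sum_x\psi(x)^21_{{\mathcal E}'_x}\to1$ in probability. By i, the mass of $\psi$ outside the ball of radius $\log^2L$ around its maximum is $o(1)$. The sites of this ball where $\psi^2<\gamma^{1/2}$ also carry mass $o(1)$. By a union bound, with probability $1-o(1)$ no ball of this radius contains more than $1+2d/\eta$ sites with $V<2\gamma^{1/2}$. These sites carry mass $o(1)$ as well. Indeed, summing the increments of $\psi^2$ along a coordinate line gives $\max\psi^2\le L^{-1}+2(E/\epsilon)^{1/2}$. All the remaining sites satisfy ${\mathcal E}'_x$, which proves the claim.

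By translation invariance on $\T$, the left side of (\ref{resample}) is at least $c/(2|\T|)$ for large $L$. We sum over $L/2000\le|x|\le L/1000$ and use $\sum\psi^2=1$. It follows that ii holds with probability at least $3c_0$ for large $L$, where $c_0>0$ depends only on $d$ and on the density.

It remains to show that iii fails with probability at most $c_0+o(1)$. The lowest eigenvalue $E_B$ of $H_B$ is strictly increasing in $V(0)$, so its distribution is continuous. Choose a deterministic $E'$ with ${\mathbb P}(E_B\le E')=L^{-1/2}$. The torus contains at least $L/\log^3L$ disjoint translates of $B$, and $E$ does not exceed any of their lowest eigenvalues, which are independent. Hence $E\le E'<E_B$ with probability $1-o(1)$. In this case $G_B\le(H_B-E')^{-1}$ entrywise. By (\ref{FM}) and Markov's inequality, for a fixed site $x_j$ the latter matrix violates (\ref{GB}) with probability at most
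\[
\sum_{x,y}C^{1+|x-y|}\epsilon^{\eta(1+|x-x_j|+|y-x_j|)/2}\le C'\epsilon^{\eta/2}.
\]

Let $l_1$ and $l_2$ be the integer parts of $(2+20\beta)\log L/|\log\epsilon|$ and $(2+21\beta)\log L/|\log\epsilon|$. On the first axis take four segments of $l_0$ sites, starting at $0$, $l_1$, $l_1+l_2$ and $2l_1+l_2$. Choose $l_0$, independently of $\epsilon$ and $L$, so that with probability at least $1-c_0/2$ each segment contains a site with $\m/8\le V\le\m/4$. For small $\epsilon$, (\ref{GB}) holds for all the $4l_0$ sites with probability at least $1-c_0/2-o(1)$. Pick one site with $\m/8\le V\le\m/4$ in each segment. Call the two middle ones $x_1$ and $x_3$, in such a way that $\psi(x_3)\le\psi(x_1)$, and let $x_2$ be the outer one next to $x_1$. Then iii holds, and the lemma is proved. \qed

\begin{thebibliography}{99}

\bibitem{Ai} M. Aizenman, {\it Localization at weak disorder: some elementary bounds}, Rev. Math. Phys. {\bf 6} (1994).

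\bibitem{AM} M. Aizenman, S. Molchanov, {\it Localization at large disorder and at extreme energies: an elementary derivation}, Comm. Math. Phys. {\bf 157} (1993).

\bibitem{AW} M. Aizenman, S. Warzel, {\it Random Operators}, Graduate Studies in Mathematics 168, AMS (2015).

\bibitem{An} P.W. Anderson, {\it Absence of diffusion in certain random lattices}, Phys. Rev. {\bf 109} (1958).

\bibitem{Ba} D.M. Basko, {\it Weak chaos in the disordered nonlinear Schr\"odinger chain: destruction of Anderson localization by Arnold diffusion}, Ann. Physics {\bf 326} (2011).

\bibitem{Bi} J. Billy et al., {\it Direct observation of Anderson localization of matter waves in a controlled disorder}, Nature {\bf 453} (2008).

\bibitem{BW} J. Bourgain, W.-M. Wang, {\it Quasi-periodic solutions of nonlinear random Schr\"odinger equations}, J. Eur. Math. Soc. {\bf 10} (2008).

\bibitem{BH} J.W. Burby, E. Hirvijoki, {\it Normal stability of slow manifolds in nearly-periodic Hamiltonian systems}, arXiv:2104.02190.

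\bibitem{CKSTT} J. Colliander, M. Keel, G. Staffilani, H. Takaoka, T. Tao, {\it Transfer of energy to high frequencies in the cubic defocusing nonlinear Schr\"odinger equation}, Invent. Math. {\bf 181} (2010).

\bibitem{CSW} H. Cong, Y. Shi, X. Wu, {\it Long-time Anderson localization for the nonlinear random Schr\"odinger equation on $\Z^d$}, J. Stat. Phys. (2024).

\bibitem{CSZ} H. Cong, Y. Shi, Z. Zhang, {\it Long-time Anderson localization for the nonlinear Schr\"odinger equation revisited}, J. Stat. Phys. {\bf 182} (2021).

\bibitem{FKS} S. Fishman, Y. Krivolapov, A. Soffer, {\it The nonlinear Schr\"odinger equation with a random potential: results and puzzles}, Nonlinearity {\bf 25} (2012).

\bibitem{Fl} S. Flach, D.O. Krimer, Ch. Skokos, {\it Universal spreading of wave packets in disordered nonlinear systems}, Phys. Rev. Lett. {\bf 102} (2009).

\bibitem{FSW} J. Fr\"ohlich, T. Spencer, C.E. Wayne, {\it Localization in disordered, nonlinear dynamical systems}, J. Stat. Phys. {\bf 42} (1986).

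\bibitem{GG} F. Giuliani, M. Guardia, {\it Arnold diffusion in Hamiltonian systems on infinite lattices}, arXiv:2204.10602.

\bibitem{KLS} V. Kaloshin, M. Levi, M. Saprykina, {\it Arnold diffusion in a pendulum lattice}, Comm. Pure Appl. Math. {\bf 67} (2014).

\bibitem{KA} G. Kopidakis, S. Aubry, {\it Intraband discrete breathers in disordered nonlinear systems. I. Delocalization}, Physica D {\bf 130} (1999).

\bibitem{KW} K.U. Kristiansen, C. Wulff, {\it Exponential estimates of symplectic slow manifolds}, J. Differential Equations {\bf 261} (2016).

\bibitem{Ma} R.S. MacKay, {\it Slow manifolds}, in: Energy Localisation and Transfer, World Scientific (2004).

\bibitem{MA} R.S. MacKay, S. Aubry, {\it Proof of existence of breathers for time-reversible or Hamiltonian networks of weakly coupled oscillators}, Nonlinearity {\bf 7} (1994).

\bibitem{MSWZ} L. Mi, Y. Sun, P. Wang, J. Zhao, {\it Super power-law long time dynamical localization for nonlinear disordered Schr\"odinger equation}, arXiv:2612.26818.

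\bibitem{Ne} A.I. Neishtadt, {\it The separation of motions in systems with rapidly rotating phase}, J. Appl. Math. Mech. {\bf 48} (1984).

\bibitem{Nen} G. Nenciu, {\it Linear adiabatic theory. Exponential estimates}, Comm. Math. Phys. {\bf 152} (1993).

\bibitem{PS} A.S. Pikovsky, D.L. Shepelyansky, {\it Destruction of Anderson localization by a weak nonlinearity}, Phys. Rev. Lett. {\bf 100} (2008).

\bibitem{Sa} A. Sacchetti, {\it Nonlinear Stark-Wannier equation}, arXiv:1703.07245.

\bibitem{Sc} T. Schwartz, G. Bartal, S. Fishman, M. Segev, {\it Transport and Anderson localization in disordered two-dimensional photonic lattices}, Nature {\bf 446} (2007).

\bibitem{WZ} W.-M. Wang, Z. Zhang, {\it Long time Anderson localization for the nonlinear random Schr\"odinger equation}, J. Stat. Phys. {\bf 134} (2009).

\end{thebibliography}

\end{document}
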